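\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\begin{document}
\title{Finite type invariants of knots beyond their Seifert matrices}
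\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The invariants of degree zero for the loop filtration of knots are the
functions of the S-equivalence class of a Seifert matrix. We show that the
rational invariants of all degrees classify a class of hyperbolic knots
completely, orientation included. The class consists of the knots without hidden
symmetries whose canonical curve passes through a simple, non-resonant root of
the Alexander polynomial. It contains infinitely many non-invertible knots.
\end{abstract}
\maketitle

The main question about a theory of finite type invariants is whether it
separates knots. For Vassiliev invariants \cite{BN} it is not even known whether
a knot can be separated from its reverse. G.~Kuperberg showed that a negative
answer would also leave some prime unoriented knots unseparated \cite{Ku1}, and
he recently proved that the orientation is invisible at four loops \cite{Ku2}.

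H.~Murakami and T.~Ohtsuki \cite{MO} found that Vassiliev invariants extract
from a Seifert matrix only its Alexander polynomial. S.~Garoufalidis and
L.~Rozansky \cite{GR} then introduced a second filtration, which underlies the
loop expansion of the Kontsevich integral and keeps the whole Seifert matrix.
Its degree zero part is S-equivalence \cite{NS,GR}. One can ask the main
question again for this \emph{loop filtration}.

In this paper we answer it positively for a class of hyperbolic knots. We know of
no earlier result that separates non-invertible knots from all other knots of such
a class by rational finite type invariants. We do not settle the question for all
knots, nor the orientation problem for ordinary Vassiliev invariants.

A simple root of the Alexander polynomial lies on a curve of irreducible
$\SL_2(\C)$-characters \cite{Bu,dR,HPS}. We define rational functions on this
curve by triple cup products, and show that their Laurent coefficients at the root
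are of finite type. When the curve reaches the hyperbolic structure, these
functions determine certain sums over triples of horoballs, and the sums determine
the oriented knot.

Several ingredients have precedents. The use of nilpotent quotients follows the
tree-level theory of \cite{GL}. Our condition on the root is that of M.~Heusener
and O.~Medjerab \cite{HM}. Twisted triple cup products of knots were studied by
T.~Nosaka \cite{No}, and Eisenstein classes are due to G.~Harder \cite{Ha}. The
way we use volume comes from N.~Dunfield \cite{Du}, and the idea of recovering a
manifold from orthodistances goes back to R.~Meyerhoff \cite{Me}.

\section{Statement of the result}

Let $\cK$ be the set of oriented knots in oriented integral homology $3$-spheres.
For $K\in\cK$ let $X$ be the exterior, $\pi$ its fundamental group,
$P=\langle\mu,\lambda\rangle$ the peripheral subgroup with its oriented meridian
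and longitude, and $\Delta$ the Alexander polynomial.

A Y-graph in $X$ \cite{GGP,Hab} is \emph{null} if its leaves have linking number
zero with $K$. Given $n$ disjoint null Y-graphs and $s\in\{0,1\}^n$, let $K_s$ be
the result of surgery on those with $s_i=1$. A function $v$ on $\cK$ is a
\emph{loop invariant of degree $d$} if
\[
 \sum_{s\in\{0,1\}^{d+1}}(-1)^{s_1+\dots+s_{d+1}}\,v(K_s)=0
\]
for every $K$ and every $d+1$ disjoint null Y-graphs. These are the finite type
invariants of \cite{GR}.

We call a root $\alpha$ of $\Delta$ \emph{admissible} if it is simple and
$\Delta(\alpha^n)\ne0$ for all $n\ge2$. For example, a simple root of maximal
modulus is admissible if that modulus exceeds $1$. A \emph{canonical curve} of a
hyperbolic knot is a component of the $\SL_2(\C)$-character variety containing a
lift of the holonomy of the oriented hyperbolic structure. We say that the knot is
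\emph{anchored} if a canonical curve contains the character of the abelian
representation $\mu\mapsto\diag(m,m^{-1})$, where $m^2$ is an admissible root. The
knot has \emph{no hidden symmetries} if the commensurator of its group in
$\PSL_2(\C)$ equals the normalizer \cite{NR}.

\begin{thm}\label{thm:main}
Let $K$ and $K'$ be oriented hyperbolic knots in $S^3$ on which all $\Q$-valued
loop invariants agree, and suppose that $K$ is anchored. Then
$\vol(K')\ge\vol(K)$. If equality holds and $K$ has no hidden symmetries, then $K$
and $K'$ are isotopic as oriented knots.
\end{thm}

Applying the inequality in both directions, and recalling that mutation preserves
hyperbolicity and volume \cite{Ru}, we obtain the following.

\begin{cor}
The $\Q$-valued loop invariants separate the oriented anchored knots in $S^3$
without hidden symmetries. They separate such a knot from its reverse, from its
mirror images and from each of its mutants, whenever these are not isotopic to it.
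\end{cor}

A hyperbolic knot with an admissible root is anchored if its irreducible
characters form a single curve up to Galois conjugation. The next statement shows
that the assertion about orientation is not vacuous.

\begin{prop}\label{prop:pretzel}
Let $p_1,p_2,p_3$ be distinct primes that are sufficiently large and whose ratios
are sufficiently close to $1$. Then the pretzel knot $P(p_1,p_2,p_3)$ is anchored,
has no hidden symmetries, and is not invertible.
\end{prop}

\begin{rem}
The invariants we use depend only on the Malcev completion of $[\pi,\pi]$, with
the action of $\mu$ and the element $\lambda$. So Theorem~\ref{thm:main} remains
true if we assume instead that these data are isomorphic for $K$ and $K'$. The
completion is trivial when $\Delta=1$, and our method says nothing in that case.
\end{rem}

\section{Null claspers and free Lie algebras}

Put $\Lambda=\C[t_0^{\pm1}]$. We fix a $\Lambda$-module $A$ that is the complex
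Alexander module of some knot, and an admissible root $\alpha=m^2$ of its order.
Write
\[
 A=\C x\oplus\C x^*\oplus A',\qquad t_0x=\alpha x,\quad t_0x^*=\alpha^{-1}x^*,
\]
where $A'$ is the sum of the other generalized eigenspaces. Let $\cK_A$ be the set
of knots with $H_1([\pi,\pi];\C)\cong A$. Let $\fL=\prod_{j\ge1}\fL_j$ be the
completed free Lie algebra on $\fL_1=A$.

A \emph{model} of $K\in\cK_A$ consists of an automorphism $t$ of $\fL$ with linear
part $t_0$ and a homomorphism
\[
 \psi\colon\pi\to\exp(\fL)\rtimes_t\Z
\]
that takes $\mu$ to the generator of $\Z$ and induces an isomorphism
$H_1([\pi,\pi];\C)\to A$. The complex Malcev Lie algebra of $[\pi,\pi]$ has
$\dim A$ generators and maps onto $\fL$, so it is isomorphic to $\fL$. Hence every
homomorphism from $[\pi,\pi]$ to a complex pro-unipotent group factors uniquely
through $\psi$.

Put $\ell=\log\psi(\lambda)$. Then $t\ell=\ell$, and $\ell$ has no linear term. Its
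quadratic term is the pairing on $A^*$ given by evaluating cup products on a
Seifert surface, which is non-degenerate by Milnor duality \cite{Mi}. After
rescaling $x^*$ we may therefore assume that
\begin{equation}\label{eq:ell}
 \ell\in[x,x^*]+[A',A']+\fL_{\ge3}.
\end{equation}
We include this condition in the definition of a model.

Let $R$ be the polynomial ring in the coordinates of $(t-t_0)|_A$ and of
$\ell-[x,x^*]$. We call a function $v\colon\cK_A\to\C$ \emph{polynomial} if there
is an element of $R$ whose value on every model of every $K\in\cK_A$ is $v(K)$.

\begin{lem}\label{lem:model}
Every knot in $\cK_A$ has a model. A polynomial function, extended by zero to
$\cK$, is a loop invariant of finite degree.
\end{lem}

\begin{proof}
Take $n\ge0$ disjoint null Y-graphs. Surgery on the $i$th one cuts out a genus
three handlebody $H_i$ and reglues it by a diffeomorphism $f_i$ acting trivially on
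$H_1(\partial H_i)$ \cite{Ma,GGP}. As the graphs are null, there is a Seifert
surface missing all the $H_i$. Join each $H_i$ to $\partial X$ by an arc that
misses this surface and starts in a disk fixed by $f_i$. Let $X_1$ be the
complement of the handlebodies and the arcs. The exterior of $K_s$ is obtained from
$X_1$ by attaching $2$-handles along the images under $f_i^{s_i}$ of three
meridians of $H_i$, for each $i$. Thus its group has a presentation
\[
 \langle\mu,y_1,\dots,y_r\mid R_1^{(s)},\dots,R_r^{(s)}\rangle
\]
in which the $y_j$ have linking number zero. Let $F$ be the free group on the
elements $\mu^ay_j\mu^{-a}$. Each relator is either independent of $s$ or has the
form $R_jc_j^{s_i}$ with $R_j\in F$ and $c_j\in[F,F]$. The longitude is a word in
$[F,F]$ independent of $s$. In particular the Alexander matrix is independent of
$s$, so $\cK_A$ and its complement are closed under null surgery.

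Let $K\in\cK_A$. The Alexander matrix gives a resolution
$0\to\Lambda^r\to\Lambda^r\to A\to0$. Call an element of $\fL$ depending on $s$
\emph{tame} if its degree $j$ part is a polynomial in $s$ of degree less than $j$,
for all $j$. If $a,b$ are tame, then so are $[a,b]$ and $s_i[a,b]$. If $t(a)$ is
tame for all $a\in A$, then $t^{\pm1}$ preserve tame elements. We construct such a
$t$, together with tame elements $Y_i=\log\psi(y_i)$, degree by degree.

In degree one we take $t_0$ and the classes of the $y_i$. In degree $j\ge2$ the
equations $\log\psi(R_i^{(s)})=0$ read
\[
 \Phi_j(Y^{(j)},t^{(j)})=B_j,\qquad
 \Phi_j\colon\fL_j^r\oplus\Hom(A,\fL_j)\to\fL_j^r .
\]
Here $B_j$ is determined by the lower degrees and has degree less than $j$ in $s$.
The linear map $\Phi_j$ is independent of $s$. Indeed, $\Phi_j(Y,\theta)$ is
obtained by evaluating the relations of $A$ on the elements $y_i+Y_i$ of the
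$\Lambda$-module $A\oplus\fL_j$ on which the generator acts by $t_0+\theta$. Every
extension of $A$ by $\fL_j$ has this form, and $\Ext^1_\Lambda(A,\fL_j)$ is the
cokernel of $\Phi_j(\cdot,0)$. So $\Phi_j$ is onto, and we solve the equation with
a fixed right inverse.

This gives models of all the $K_s$. The quadratic term of $\ell$ is independent of
$s$, so one rescaling achieves \eqref{eq:ell} for all $s$. A coordinate of degree
$j$ of $t$ or $\ell$ is a polynomial in $s$ of degree less than $j$. Hence, for a
polynomial function $v$, the degree of $v(K_s)$ in $s$ is bounded independently of
$K$ and $n$. The alternating sum vanishes once $n$ exceeds this bound.
\end{proof}

Let $e_1,e_2$ be the standard basis of $\C^2$, and $e,h,f$ that of
$\mathfrak{sl}_2$. For $k\ge1$ put $V_k=\operatorname{Sym}^{2k}\C^2$, and fix an
equivariant isomorphism $\mathfrak{sl}_2\cong V_1$. The matrix
$\mu_0=\diag(m,m^{-1})$ acts on $V_k$ with the eigenvalues $\alpha^n$,
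$|n|\le k$. Let $n_k=(e_1e_2)^k$ be the fixed vector. As $\alpha$ is admissible and
$\Delta(1)\ne0$, we have
\begin{equation}\label{eq:split}
 \Hom(A,V_k)=N_+\oplus N_-\oplus N',
\end{equation}
where $N_+=\Hom(\C x,\C\,en_k)$, $N_-=\Hom(\C x^*,\C\,fn_k)$, and the operator
$\phi\mapsto\phi t_0-\mu_0\phi$ is zero on $N_\pm$ and invertible on $N'$.

By \cite{HPS}, the abelian character $\mu\mapsto\mu_0$ of a knot in $\cK_A$ lies on
exactly one component $C$ of the character variety besides the abelian one.
Moreover $C$ is a curve and is smooth at that point. Near the point, let $M$ be the
eigenvalue of $\mu$ close to $m$, and let $L=e^u$ be the corresponding eigenvalue
of $\lambda$, with $u=0$ at the point.

\begin{lem}\label{lem:rep}
A model of $K$ determines a representation $\rho\colon\pi\to\SL_2(\C[[\delta]])$
with $\rho(\mu)$ diagonal, whose restriction to $[\pi,\pi]$ comes from a Lie
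homomorphism $r\colon\fL\to\mathfrak{sl}_2[[\delta]]$ with
\[
 r(x)\equiv\delta e,\qquad r(x^*)\equiv\delta f,\qquad r(A')\equiv0\pmod{\delta^2}.
\]
The entries of $r|_A$ and $\rho(\mu)$ are given by fixed elements of
$R[[\delta]]$. The character of $\rho$ lies on $C$, the function $u$ is a local
parameter of $C$, and $u=\delta^2+O(\delta^4)$.
\end{lem}

\begin{proof}
Write $r|_A=\delta r_1$ and $\rho(\mu)=\mu_0\exp(\e h/2)$. Prescribe the
$N_\pm$-components of $r_1$ to be $x\mapsto e$ and $x^*\mapsto f$. We must solve
\[
 \delta^{-1}\bigl(r(ta)-\Ad\rho(\mu)\,r(a)\bigr)=0\qquad(a\in A).
\]
First omit the $N_-$-component of this equation. At $\delta=0$ there is the
solution with $\e=0$ and with vanishing $N'$-component. The Jacobian in these
unknowns is a constant invertible matrix, since the derivative in $\e$ has a
non-zero $N_+$-component. So there is a unique formal solution over $R[[\delta]]$.

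The homomorphism $r'=\Ad\rho(\mu)^{-1}\circ r\circ t$ now agrees with $r$ on $x$
and on $A'$, and $r'(x^*)-r(x^*)=cf$ for some series $c$. By \eqref{eq:ell},
$r'(\ell)-r(\ell)=c(\delta h+O(\delta^2))$. But
$r'(\ell)=\Ad\rho(\mu)^{-1}r(\ell)$ has the same $h$-component as $r(\ell)$. Hence
$c=0$, and $\rho$ is a representation.

We have $r(\ell)=uh$ with $u=\delta^2+\cdots$. In particular $\rho$ is irreducible,
and its character lies on $C$. By uniqueness, replacing $\delta$ by $-\delta$
conjugates $\rho$ by $\diag(i,-i)$. So the character is a series in $\delta^2$, and
$u$ is a local parameter.
\end{proof}

\section{Triple products along the curve of a root}

Write $\pa{v}{w}=\det(v,w)$ on $\C^2$, and give $V_k$ the invariant pairing
$\pa{v^{2k}}{w^{2k}}=\pa vw^{2k}$. For $\bk=(k_1,k_2,k_3)$ put
\[
 a_1=k_2+k_3-k_1+1,\quad a_2=k_3+k_1-k_2+1,\quad a_3=k_1+k_2-k_3+1 .
\]
If all $a_i\ge1$, there is an invariant trilinear form $T_\bk$ on
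$V_{k_1}\times V_{k_2}\times V_{k_3}$ with
\[
 T_\bk(v_1^{2k_1},v_2^{2k_2},v_3^{2k_3})
 =\pa{v_2}{v_3}^{a_1-1}\pa{v_3}{v_1}^{a_2-1}\pa{v_1}{v_2}^{a_3-1}.
\]
We call $\bk$ \emph{good} if all $a_i\ge4$. Good triples correspond bijectively to
triples of integers $a_i\ge4$ of equal parity, and they have $k_i\ge3$.

For a representation $\rho\colon\pi\to\SL_2(\C)$ put
\[
 Q=\rho(\mu)-\rho(\mu)^{-1}\in V_1,\qquad D=(\tr\rho(\mu))^2-4 .
\]
The power $Q^k\in V_k$ is fixed by $P$. We have
\[
 \pa{Q^k}{Q^k}=b_kD^k,\qquad
 T_\bk(Q^{k_1},Q^{k_2},Q^{k_3})=c_\bk D^{(k_1+k_2+k_3)/2}
\]
with universal constants. Here $b_k\ne0$, and $c_\bk\ne0$ exactly when
$k_1+k_2+k_3$ is even. This is the classical rule for the Clebsch--Gordan
coefficient of three vectors of weight zero.

We call $\rho$ \emph{regular} if the eigenvalues of $\rho(\mu)$ are not roots of
unity and, for each $k\ge1$, the space $H^1(X;V_k)$ is spanned by a class $\zeta_k$
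with
\begin{equation}\label{eq:norm}
 \pa{\zeta_k(\lambda)}{Q^k}=1 .
\end{equation}
The left side does not depend on the representing cocycle. For regular $\rho$ we
have $V_k^P=\C Q^k$, and the other weight spaces have no cohomology on
$\partial X$. So we may choose the cocycle with
\[
 \zeta_k(\lambda)=Q^k/(b_kD^k),\qquad\zeta_k(\mu)=\tau_k\,\zeta_k(\lambda)
\]
for a number $\tau_k=\tau_k(\rho)$.

We want to integrate a product of three of these classes. When $k_1+k_2+k_3$ is
even, which is the case sensitive to orientation, the integral depends on choices
at the boundary. We remove this dependence by taking differences. Let $\bk$ be
good. If $k_1+k_2+k_3$ is odd, put
\[
 U_i=V_{k_i},\qquad z_i=\zeta_{k_i},\qquad\cT=T_\bk .
\]
If it is even, put $\widehat T_\bk=b_{k_1}b_{k_2}b_{k_3}c_\bk^{-1}T_\bk$ and
\begin{equation}\label{eq:diff}
 U_i=V_{k_i}\oplus V_{k_i+2},\quad z_i=(\zeta_{k_i},\zeta_{k_i+2}),\quad
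 \cT=\sum_{\mathbf j\in\{0,1\}^3}(-D)^{j_1+j_2+j_3}\,\widehat T_{\bk+2\mathbf j}.
\end{equation}
In both cases
\begin{equation}\label{eq:anomaly}
 \cT\bigl(g,z_2(\mu),z_3(\lambda)\bigr)=\cT\bigl(g,z_2(\lambda),z_3(\mu)\bigr)
 \qquad\text{for all }g\in U_1^P,
\end{equation}
and likewise in the other two arguments. In the odd case both sides vanish. In the
even case, for $g=Q^{k_1}$ or $Q^{k_1+2}$, the difference is a multiple of
\[
 \sum_{j_2,j_3\in\{0,1\}}(-1)^{j_2+j_3}\bigl(\tau_{k_2+2j_2}-\tau_{k_3+2j_3}\bigr)=0 .
\]

Represent $z_i$ by a closed $U_i$-valued $1$-form $\omega_i$ whose restriction to
the flat torus $\partial X$ is translation invariant with values in $U_i^P$. Define
\[
 I_\bk(\rho)=\int_X\cT(\omega_1\wedge\omega_2\wedge\omega_3).
\]
Two choices of $\omega_i$ differ by $dg$, where $g|_{\partial X}$ is a constant in
$U_i^P$. By Stokes' theorem and \eqref{eq:anomaly}, the number $I_\bk(\rho)$ is well
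defined. It depends only on the conjugacy class of $\rho$.

We need an algebraic formula for it. Let $\mathfrak h=U_1\oplus U_2\oplus U_3^*$ be
the two-step nilpotent Lie algebra whose only non-zero bracket is the map
$U_1\times U_2\to U_3^*$ given by $\cT$.

\begin{lem}\label{lem:heis}
For regular $\rho$ there is a homomorphism
\[
 \tilde\rho\colon\pi\to\exp(\mathfrak h)\rtimes\SL_2(\C),\qquad
 \tilde\rho(g)=\exp\bigl(z_1(g)+z_2(g)+y(g)\bigr)\rho(g),
\]
with $y(P)\subset(U_3^*)^P$. For any such homomorphism, up to a universal sign,
\[
 I_\bk(\rho)=\pa{y(\mu)}{z_3(\lambda)}-\pa{y(\lambda)}{z_3(\mu)}.
\]
\end{lem}

\begin{proof}
The obstruction to the existence of $y$ lies in $H^2(X;U_3^*)$. By
\eqref{eq:anomaly} we can take $y=0$ on $P$, so the obstruction vanishes on
$\partial X$. The restriction $H^1(X;U_3)\to H^1(\partial X;U_3)$ is injective by
regularity. By Poincar\'e duality, so is the restriction on $H^2(X;U_3^*)$. Hence
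$y$ exists. On $P$ it is a cocycle, and a coboundary moves its values there into
$(U_3^*)^P$.

Choose a flat connection with holonomy $\tilde\rho$ whose $\mathfrak h$-part
$\omega_1+\omega_2+\eta$ is translation invariant on $\partial X$. Flatness says
that $d\eta=-[\omega_1\wedge\omega_2]$. Therefore
$I_\bk=\pm\int_{\partial X}\pa{\eta\,\wedge}{\omega_3}$, which is the stated
expression.
\end{proof}

So regularity, $\tau_k$ and $I_\bk$ make sense over any field that can be embedded
in $\C$, such as $\C((\delta))$, and they commute with extension of the field.

\begin{prop}\label{prop:ft}
For $K\in\cK_A$, the generic representation on $C$ is regular. The functions
$\tau_k$ and $I_\bk$ are rational functions on $C$. The coefficients of the Laurent
expansions of $M$, $\tau_k$ and $I_\bk$ in $u$ are polynomial functions on $\cK_A$,
and hence are loop invariants.
\end{prop}

\begin{proof}
We work with the representation $\rho$ of Lemma~\ref{lem:rep}, which is a generic
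point of $C$. Consider a lift of $\rho$ to $V_k\rtimes\SL_2$ or to
$\exp(\mathfrak h)\rtimes\SL_2$ over $\C((\delta))$. As $\pi$ is finitely generated,
the unipotent part of the lift takes values in an invariant $\C[[\delta]]$-lattice.
So $[\pi,\pi]$ is mapped to a pro-unipotent group, and the lift is given there by a
Lie homomorphism from $\fL$ that intertwines $t$ with conjugation by the image of
$\mu$.

Every class in $H^1(X;V_k)$ has a cocycle $\zeta$ with
$\zeta(\mu)=\delta^{-1}\e n_k$ for a scalar $\e$. It is unique up to multiples of
the coboundary of $n_k$, which is non-zero. Write the corresponding Lie
homomorphism as $r+\phi$. The intertwining condition is
\begin{equation}\label{eq:lin}
 \phi(ta)-\rho(\mu)\phi(a)+\e\,\delta^{-1}r(ta)n_k=0\qquad(a\in A).
\end{equation}
This is a linear system in $(\phi|_A,\e)$ with coefficients in $R[[\delta]]$. In
the notation of \eqref{eq:split}, its block $N'\oplus\C\e\to N'\oplus N_+$ is a
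constant invertible matrix modulo $\delta$. So a solution is determined by its two
$N_\pm$-components, by formulas with coefficients in $R[[\delta]]$. This gives
$\dim H^1(X;V_k)\le1$. The image of $H^1(X;V_k)$ in the two-dimensional space
$H^1(\partial X;V_k)$ has half the dimension. Hence equality holds, and the
$N_\pm$-components of a cocycle can be prescribed freely.

Take them to be $x\mapsto en_k$ and $0$. The vector $\zeta(\lambda)=\phi(\ell)$ is a
multiple of $n_k$, because $\lambda$ commutes with $\mu$. By \eqref{eq:ell} it is
$-\delta fen_k+O(\delta^2)$. Its coefficient is thus a unit of $R((\delta))$, and so
is the ratio of $Q^k$ to $n_k$. Therefore $\rho$ is regular, and both $\tau_k$ and
the solution of \eqref{eq:lin} normalized by \eqref{eq:norm} are given by formulas
over $R((\delta))$.

Next consider a lift as in Lemma~\ref{lem:heis}. On each summand of $U_3^*$, the
intertwining condition is the system \eqref{eq:lin} with a right side that is
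bilinear in the solutions already found. Adding a cocycle to $y$, we make its
$N_\pm$-components zero. Then $y(\mu)$ and $y(\lambda)$, and hence $I_\bk$, are given
by formulas over $R((\delta))$.

The formulas defining $\tau_k$ and $I_\bk$ are algebraic and invariant under
conjugation, so they define rational functions on $C$. Finally, $u=\delta^2+\cdots$
can be inverted over $R$, so the coefficients of the expansions in $u$ lie in $R$.
Now apply Lemma~\ref{lem:model}.
\end{proof}

\section{Triple products at the hyperbolic structure}\label{sec:eis}

In this section $K$ is any oriented hyperbolic knot in $S^3$. Let $\rho_0$ be a
lift of its holonomy with
$\rho_0(\mu)=\pm\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and let
$\Gamma\subset\PSL_2(\C)$ be the image. Put
\[
 \Xi=\Gamma e_1\subset(\C^2\setminus0)/\pm1 .
\]
Distinct elements of $\Xi$ are linearly independent. For each $B$ there are only
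finitely many $\Gamma$-orbits of pairs of distinct $v,v'\in\Xi$ with
$|\pa v{v'}|\le B$, since these correspond to arcs of bounded length between
horoballs. The meridians of $K$ are the transvections
$p_v\colon w\mapsto w+\pa vw v$ with $v\in\Xi$. Reversing $K$ replaces $\Xi$ by
$i\Xi$.

For good $\bk$ we define
\[
 S_\bk(K)=\sum\pa{v_2}{v_3}^{-a_1}\pa{v_3}{v_1}^{-a_2}\pa{v_1}{v_2}^{-a_3},
\]
where the sum is over the $\Gamma$-orbits of ordered triples of distinct elements
of $\Xi$. The terms are well defined because the $a_i$ have equal parity.
Convergence is proved below.

A point $(z,H)$ of the upper half-space $\HH^3$ determines the Hermitian norm on
$\C^2$ for which $H^{1/2}e_1$ and $H^{-1/2}(ze_1+e_2)$ are orthonormal. This
assignment is equivariant, and it gives norms on the $V_k$. For $v\ne0$ let $w_v$
be the vector orthogonal to $v$ with $\pa v{w_v}=1$. It is a function on $\HH^3$.
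Put
\[
 \omega_v^k=w_v^{2k}\,\pa{dw_v}{w_v}.
\]
For $v=e_1$ this is $(ze_1+e_2)^{2k}dz$. By equivariance, $\omega^k_v$ is a closed
$V_k$-valued $1$-form whose norm is a constant times $|v|^{-2k-2}$.

For $\sigma>2$ the Eisenstein series $\sum_{v\in\Xi}|v|^{-2\sigma}$ converges
locally uniformly, and the sum of the terms with $v\ne e_1$ is $O(H^{2-\sigma})$ as
$H\to\infty$ \cite{EGM}. So for $k\ge2$ the sum $E_k=\sum_{v\in\Xi}\omega_v^k$ is a
closed form on $\HH^3/\Gamma$, and
\begin{equation}\label{eq:est}
 |\omega^k_{e_1}|=O(H^{k+1}),\qquad\sum_{v\ne e_1}|\omega_v^k|=O(H^{1-k}).
\end{equation}
The closed scalar form $\pa{E_k}{e_1^{2k}}$ on the cusp differs from $dz$ by a form
whose norm tends to zero. Hence its period along $\lambda$ is the translation
parameter of $\rho_0(\lambda)$. In particular, the left side of \eqref{eq:norm} for
$E_k$ is a non-zero number that depends only on $\rho_0|_P$.

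\begin{lem}\label{lem:unfold}
For good $\bk$ the series $S_\bk(K)$ converges absolutely, and
\[
 \int_{\HH^3/\Gamma}T_\bk(E_{k_1}\wedge E_{k_2}\wedge E_{k_3})=\kappa_\bk S_\bk(K),
\]
where $\kappa_\bk\ne0$ is independent of $K$.
\end{lem}

\begin{proof}
Expand the integrand as a sum over triples $(v_1,v_2,v_3)$. A term with two equal
entries vanishes, since $dz\wedge dz=0$. By \eqref{eq:est}, the sum of the norms of
the other terms is $O(\sum_iH^{4-a_i})$ in the cusp, and so it is bounded. We may
therefore unfold the integral into a sum, over orbits of distinct triples, of
integrals over $\HH^3$.

At a given point, the complexified cotangent space is isomorphic to $V_1$ as a
module over the stabilizer $\operatorname{SU}(2)$. Under a suitable isomorphism,
$\pa{dw_v}{w_v}$ corresponds to $w_v^2$. It suffices to check this for $v=e_1$,
where $dz$ and $w_v^2$ are extremal vectors of the same weight. Also
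$w_1^2\wedge w_2^2\wedge w_3^2$ is a fixed non-zero multiple of
$\pa{w_2}{w_3}\pa{w_3}{w_1}\pa{w_1}{w_2}$, and
\[
 \pa{w_v}{w_{v'}}=\frac{q(v,v')}{\pa v{v'}},\qquad
 q(v,v')=\frac{|\pa v{v'}|^2}{|v|^2|v'|^2}>0 .
\]
So the integral for $(v_1,v_2,v_3)$ is the corresponding term of $S_\bk$, times a
fixed non-zero constant, times
\[
 \int_{\HH^3}q(v_2,v_3)^{a_1}q(v_3,v_1)^{a_2}q(v_1,v_2)^{a_3}\,d\vol .
\]
This positive number depends only on the three lines $\C v_i$. It is therefore the
same for all triples.
\end{proof}

Now let $K'$ be a second such knot, with corresponding objects marked by primes.
Suppose that $\rho_0$ and $\rho_0'$ agree on $\mu$ and on $\lambda$. They then
define local systems $V_k$ on the closed manifold
\[
 Z=X\cup(-X'),
\]
where the gluing matches the meridians and the longitudes.

\begin{lem}\label{lem:glue}
Let $\bk$ be good. Suppose that $\xi_i\in H^1(Z;V_{k_i})$ restricts to $[E_{k_i}]$
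on $X$ and to $[E'_{k_i}]$ on $X'$, for $i=1,2,3$. Then
\[
 T_\bk(\xi_1\cup\xi_2\cup\xi_3)[Z]=\kappa_\bk\bigl(S_\bk(K)-S_\bk(K')\bigr).
\]
\end{lem}

\begin{proof}
Truncate both cusps at a large height $H$, and regard $Z$ as the union of the two
truncated manifolds along the common torus $\Sigma_H$. Its area is $O(H^{-2})$.

For $k=k_i$, the form $E_k-E_k'$ is exact on $\Sigma_H$ and has norm $O(H^{1-k})$.
We claim that it has a primitive $g_i$ whose root mean square norm is
$O(H^{1-k})$. Trivialize $V_k$ by the orthonormal frame above, and use the
coordinate $\hat z=z/H$. The twisted differential becomes $d+e\,d\hat z$, where $e$
is the fixed nilpotent matrix. On a non-constant Fourier mode, its
$d\overline{\hat z}$-component is bounded below, uniformly for $H\ge1$. On the
constant mode it is the map $e$, which is bounded below on a complement of its
kernel. This proves the claim.

Extend $g_i$ over the truncation of $X'$. The forms $E_{k_i}$ and $E'_{k_i}+dg_i$
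agree on $\Sigma_H$ and define a class on $Z$. By Stokes' theorem, the product of
these three classes is the difference of the two truncated integrals of
Lemma~\ref{lem:unfold}, plus three integrals over $\Sigma_H$. Each of the latter
contains one $g_i$ and two forms $E$ or $E'$. The product of the two leading terms
$\omega_{e_1}$ vanishes. So \eqref{eq:est} bounds these integrals by
$O(H^{-2}\sum_jH^{4-a_j})$, which tends to zero.

The class just constructed differs from $\xi_i$ by the Mayer--Vietoris image of a
multiple of $e_1^{2k_i}$. For $i=1$, say, such a change alters the product by a
multiple of $\int_{\Sigma_H}T_\bk(e_1^{2k_1},E_{k_2}\wedge E_{k_3})$. This integral
is independent of $H$, and it tends to zero by the same estimate, because
$|e_1^{2k_1}|=O(H^{-k_1})$. So it vanishes. Now let $H\to\infty$.
\end{proof}

\begin{prop}\label{prop:rigid}
Suppose that $\rho_0$ and $\rho_0'$ agree on $\mu$ and $\lambda$, that
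$S_\bk(K)=S_\bk(K')$ for all good $\bk$, and that $K$ has no hidden symmetries. Then
$K$ and $K'$ are isotopic as oriented knots.
\end{prop}

\begin{proof}
For a triple put $B_1=\pa{v_2}{v_3}$, $B_2=\pa{v_3}{v_1}$ and $B_3=\pa{v_1}{v_2}$.
The sums
\[
 \sum(B_1B_2B_3)^{-\e}B_1^{-2n_1}B_2^{-2n_2}B_3^{-2n_3}\qquad(\e\in\{0,1\},\ n_i\ge2)
\]
agree for $K$ and $K'$. Suppose that an absolutely convergent series
$\sum_bc_b\,b^{-n}$, indexed by a closed discrete subset of $\C$ missing $0$,
vanishes for all $n\ge2$. Then all $c_b=0$, as one sees from the poles of its
generating function. We apply this to $n_1,n_2,n_3$ in turn. For each value of
$(B_1^2,B_2^2,B_3^2)$, it shows that the number of orbits of triples and the sum of
$(B_1B_2B_3)^{-1}$ over them are the same for the two knots. So the same quadruples
$(B_1^2,B_2^2,B_3^2,B_1B_2B_3)$ occur. Such a quadruple determines a triple in
$\C^2/\pm1$ up to $\PSL_2(\C)$. Thus every triple in $\Xi$ lies in a translate
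$g\Xi'$.

Fix distinct $v_1,v_2\in\Xi$. Only finitely many translates
$\Xi_j=g_j\Xi'$, $1\le j\le r$, contain both, and by the above they cover $\Xi$. Put
$\Gamma_j=g_j\Gamma'g_j^{-1}$, and choose a subset $\Xi_0\subset\Xi$ with $r+1$
elements. For each $\gamma\in\Gamma$ there are distinct $v,v'\in\Xi_0$ and an index
$j$ with $\gamma v,\gamma v'\in\Xi_j$. This pair lies in one of finitely many
$\Gamma_j$-orbits. If $\gamma$ and $\gamma'$ give the same $v,v',j$ and the same
orbit, then $\gamma'\gamma^{-1}\in\Gamma_j$, since the stabilizer of the pair in
$\PSL_2(\C)$ is trivial. So $\Gamma$ is covered by finitely many cosets of the
subgroups $\Gamma\cap\Gamma_j$. By B.~H.~Neumann's lemma \cite{Ne}, one of these
subgroups has finite index. For this $j$, the lattices $\Gamma$ and $\Gamma_j$ are
commensurable.

As $K$ has no hidden symmetries, $\Gamma_j$ normalizes $\Gamma$. An element of the
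normalizer that fixes $\infty$ takes $\lambda$ to $\lambda^{\pm1}$, so it
multiplies $e_1$ by a fourth root of unity. Hence
$\Xi_j=\Gamma_jv_1\subset\Xi\cup i\Xi$. The group $\Gamma_j$ is generated by its
meridians $p_v$, $v\in\Xi_j$, and $p_{iv}=p_v^{-1}$. So $\Gamma_j\subset\Gamma$. Each
of the two groups has one cusp, and their stabilizers of $v_1$ coincide. Therefore
$\Gamma_j=\Gamma$, and then $\Xi_j=\Gamma v_1=\Xi$.

We have found an orientation-preserving isometry of the complements that takes the
oriented meridian of $K'$ to that of $K$. It extends to an orientation-preserving
homeomorphism of $S^3$ taking the oriented knot $K'$ to $K$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We use two known results about a hyperbolic knot exterior $X$.

\begin{enumerate}
\item[(V)] The signed volume of a representation is a continuous function on the
character variety. It vanishes on abelian characters, is at most $\vol(K)$, and
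equals $\vol(K)$ at a lift of the holonomy \cite{Du,Fr}. Along a smooth path on
which $\tr\mu\ne\pm2$, its differential is a universal multiple of
$\log|L|\,d\arg M-\log|M|\,d\arg L$ \cite{CCGLS}. If the volumes of a sequence of
representations tend to $\vol(K)$, then their images in $\PSL_2(\C)$ converge to
the holonomy after conjugation \cite{FS}.
\item[(C)] For a lift of the holonomy and $k\ge1$, the space $H^1(X;V_k)$ is
one-dimensional \cite{MP}.
\end{enumerate}

Let $K$ and $K'$ be as in the theorem. Composing with $\Q$-linear maps $\C\to\Q$,
we see that all $\C$-valued loop invariants agree on them. Let $A$ be the Alexander
module of $K$, and choose $m$ so that the curve $C$ of $K$ is canonical. The
characteristic function of $\cK_A$ has degree zero, so $K'\in\cK_A$. Let $C'$ be
its curve for the same $m$.

Let $W\subset C\times C'$ be the Zariski closure of the germ on which the two local
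parameters $u$ are equal. It is irreducible. By Proposition~\ref{prop:ft}, the
following identities hold on $W$:
\begin{equation}\label{eq:W}
 \chi|_P=\chi'|_P,\qquad\tau_k(\chi)=\tau_k(\chi'),\qquad I_\bk(\chi)=I_\bk(\chi').
\end{equation}
Since $\tr\lambda$ is not constant, $W$ is a curve, and it dominates both $C$ and
$C'$.

\begin{proof}[The inequality]
By (V) and the first identity in \eqref{eq:W}, the function
$\vol(\chi)-\vol(\chi')$ is locally constant on $W$ outside a finite set. So it is
constant. It vanishes at the pair of abelian characters, and hence everywhere.
Choose $(\chi_n,\chi_n')\in W$ with $\chi_n$ tending to the character $\chi_0$ of a
lift of the holonomy of $K$. Then $\vol(\chi_n')\to\vol(K)$, and so
$\vol(K')\ge\vol(K)$.
\end{proof}

\begin{proof}[The case of equality]
By (V), a subsequence of $\chi_n'$ tends to the character $\chi_0'$ of a lift of
the holonomy of $K'$. Thus $(\chi_0,\chi_0')\in W$. Parametrize a branch of $W$
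through this point by a small disk, and lift it to holomorphic families of
representations $\rho_s$ and $\rho_s'$.

The matrices $\rho_s(\mu)$ and $\rho_s'(\mu)$ are non-central and have equal
traces. So we may conjugate the families holomorphically to make them equal, with
$\rho_0(\mu)$ as in Section~\ref{sec:eis}. The function $D$ is not constant on a
canonical curve. For $D\ne0$, the matrix $\rho_s(\lambda)$ is determined by
$\rho_s(\mu)$, $\tr\lambda$ and $\tr\mu\lambda$. Hence
$\rho_s(\lambda)=\rho_s'(\lambda)$ for all $s$, and we have a holomorphic family of
local systems $V_k$ on $Z$.

Fix a good $\bk$. Only finitely many $k$ will be involved, and we shrink the disk
accordingly. By (C), semicontinuity and duality, $H^1(X;V_k)$ and $H^1(X';V_k)$ have
dimension one for all $s$. The cohomology of $\partial X$ also has constant
dimension. At $s=0$ the two spaces are spanned by $E_k$ and $E_k'$, for which the
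left side of \eqref{eq:norm} has the same non-zero value. So there are holomorphic
families of cocycles $\zeta_k(s)$ and $\zeta_k'(s)$ satisfying \eqref{eq:norm}. At
$s=0$ they represent the same non-zero multiple of $[E_k]$ and of $[E_k']$.

For generic $s$ they are cohomologous on $\partial X$, by the second identity in
\eqref{eq:W}. The coboundary map of $\partial X$ has constant rank, so their
difference has a primitive that is holomorphic on the whole disk. They therefore
glue to a holomorphic family of cocycles on $Z$. Let $\xi_i(s)$ be the resulting
classes with values in $U_i$, and put
\[
 \Theta(s)=\cT\bigl(\xi_1(s)\cup\xi_2(s)\cup\xi_3(s)\bigr)[Z].
\]
This is a holomorphic function of $s$.

For generic $s$, the $\xi_i(s)$ can be represented by forms that are translation
invariant on the gluing torus, with values there in $U_i^P$. Hence
$\Theta(s)=I_\bk(\rho_s)-I_\bk(\rho_s')$, which is zero by \eqref{eq:W}. So
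$\Theta(0)=0$. At $s=0$ we have $D=0$. Only the term $\mathbf j=0$ of
\eqref{eq:diff} survives, and in both parities $\cT$ is a non-zero multiple of
$T_\bk$. Lemma~\ref{lem:glue} now gives $S_\bk(K)=S_\bk(K')$. This holds for every
good $\bk$, and Proposition~\ref{prop:rigid} completes the proof.
\end{proof}

\section{Proof of Proposition~\ref{prop:pretzel}}

The knot $K=P(p_1,p_2,p_3)$ is hyperbolic, and it is not invertible \cite{Tr}. It is
a long Dehn filling of a fixed fully augmented link, and such fillings have no
hidden symmetries \cite{HMW}. Its Alexander polynomial is $dt^2-(2d-1)t+d$, where
$4d=p_1p_2+p_2p_3+p_3p_1+1$. The two roots are mutually inverse and are not
algebraic integers, so both are admissible. A reducible character on a curve of
irreducible characters comes from a root of $\Delta$ \cite{CCGLS}. It therefore
suffices to find a reducible character on a canonical curve $C$.

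Let $x_1,x_2,x_3$ be the meridians of the three top arcs of the standard diagram.
They generate $\pi$. Put $\xi=\tr x_j$ and $s_j=\tr(x_{j+1}x_{j-1}^{-1})$, and let
$\sigma_1,\sigma_2,\sigma_3$ be the elementary symmetric functions of the $s_j$. We
write $s_j=2\cos2\theta_j$. By H.~Chen \cite{Ch}, on every curve of irreducible
characters either the elements $x_{j+1}x_{j-1}^{-1}$ have finite order, or there is
a rational function $\kappa$ with
\begin{gather}
 \frac{\sin p_j\theta_j}{\sin\theta_j}
 =\kappa\,(\sigma_1-2-2s_j)\,\frac{\cos p_j\theta_j}{\cos\theta_j}
 \qquad(j=1,2,3),\label{eq:chen1}\\
 \xi^2\bigl(\kappa^{-2}-(\sigma_1+2)^2+4\sigma_2+16\bigr)
 =4\bigl(4+\sigma_3+2\sigma_2-\sigma_1^2\bigr).\label{eq:chen2}
\end{gather}
(Here $\kappa^{-1}=\sigma_1+2-2\lambda$ in the notation of \cite{Ch}.) The holonomy
is faithful, so $C$ is of the second kind.

The equations \eqref{eq:chen1} are polynomial in $(s_1,s_2,s_3,\kappa)$, and they
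define a variety $Y$ over $\Q$. Its points with $\kappa=0$ are given by
$s_j=2\cos(2\pi n_j/p_j)$ with $0<n_j<p_j/2$. Near each of them $Y$ is a smooth
curve. They form a single Galois orbit, because the $p_j$ are distinct primes.

By J.~Porti \cite{Po}, there are hyperbolic cone structures on $(S^3,K)$ whose
angles increase to $\pi$ and whose holonomies converge to a representation onto the
reflection group of the hyperbolic triangle with angles $\pi/p_j$. These cone
structures deform to the complete one \cite{Ko}, so $C$ contains a lift of the
limit. At this character $\xi=0$. The right side of \eqref{eq:chen2} equals
$4(2-\tr[x_2x_3^{-1},x_3x_1^{-1}])$, and it is non-zero there because the triangle
group is irreducible. So $\kappa=0$ there. Thus $C$ maps onto a component $Y_0$ of
$Y$ through a point of our Galois orbit.

Next we join a point of this orbit to the point $s_1=s_2=s_3=2$. Put
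\[
 p_j\theta_j=r_j\varphi,\qquad r_1=1,\qquad
 \beta_j=(\sigma_1-2-2s_j)\tan\theta_j .
\]
Then \eqref{eq:chen1} reads $\tan r_j\varphi=\kappa\beta_j$. Eliminating $\kappa$
gives
\[
 G_j=\frac{\beta_1\sin r_j\varphi\cos\varphi-\beta_j\sin\varphi\cos r_j\varphi}
 {-4\varphi\,\theta_1^3}=0\qquad(j=2,3).
\]
For small angles,
$\beta_j=-4\theta_j(\theta_1^2+\theta_2^2+\theta_3^2-2\theta_j^2)+\cdots$. So $G_j$
is analytic in $\varphi\in[0,\pi]$, in $(r_2,r_3)$ near $(1,1)$, and in the
parameters $(1/p_1,\,p_1/p_2,\,p_1/p_3)$ near $(0,1,1)$. At the parameter value
$(0,1,1)$ we have the solution $r_2=r_3=1$. The Jacobian in $(r_2,r_3)$ is then the
scalar matrix
\[
 1+\frac{3\sin2\varphi}{2\varphi},
\]
which is positive on $[0,\pi]$ because $\pi>3$. By the implicit function theorem,
for our $p_j$ there is an analytic solution $r_j(\varphi)$ close to $1$ on all of
$[0,\pi]$. It gives an arc in a single component $Y_1$ of $Y$. At $\varphi=\pi$ we
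have $r_j=1$ and $\kappa=0$. Hence $Y_0$ is a Galois conjugate of $Y_1$.

As $\varphi\to0$, the numbers $\e_j=2-s_j$ tend to zero, and their ratios stay
close to $1$. Put $\Pi=2(\e_1\e_2+\e_2\e_3+\e_3\e_1)-\e_1^2-\e_2^2-\e_3^2$. Then
\eqref{eq:chen2} and \eqref{eq:chen1} give
\[
 \xi^2=\frac{4(\Pi-\e_1\e_2\e_3)}{\Pi+\kappa^{-2}},\qquad
 \kappa^{-1}\sim\frac{\e_1-\e_2-\e_3}{p_1}.
\]
So $\xi^2$ has a limit strictly between $0$ and $4$. Thus $Y_1$, and with it $Y_0$,
has a place at which all $s_j=2$ and $\xi^2$ is finite and different from $4$. All
traces are integral over $\C[\xi,s_1,s_2,s_3]$, so $C$ has a character with these
values.

In a representation with this character, any two of the $x_j$ share an eigenvector
with the same eigenvalue, since $\tr x_ix_j^{-1}=2$. There are three pairs and only
two eigenvalues, so all three $x_j$ share an eigenvector. The character is
reducible, and $K$ is anchored. \qed

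\end{document}
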